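\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\hM}{\widehat M}
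\newcommand{\aff}{\mathrm{aff}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator*{\Tot}{Tot}

\title{Uniform twisted homological stability for smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the cohomology of the space of smooth degree $d$ hypersurfaces in $\PP^n$ with coefficients in an arbitrary irreducible representation of the symplectic or orthogonal monodromy group.
We prove that it stabilizes in a range which is linear in $d$ and independent of the representation, and that in this range only partitions of size at most $3i$ contribute in degree $i$.
The main step is a uniform stability theorem for the discriminant complements of the singularities $x^k+h$.
It extends the theorem of Miller, Patzt, Petersen and Randal-Williams on braid groups to every dimension, and is proved using perverse sheaves and classical invariant theory.
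\end{abstract}

\tableofcontents

\section{Introduction}

Fix $n\ge 2$ and let $U_d$ be the space of non-singular complex forms of degree $d$ in $n+1$ variables.
The primitive middle homology groups of the corresponding hypersurfaces in $\PP^n$ form a local system $M$ on $U_d$.
Here and below all homology and cohomology is taken over $\CC$.
The intersection form on $M$ is alternating for even $n$ and symmetric for odd $n$, and for $d\ge 4$ the monodromy is Zariski dense in $\mathrm{Sp}(M)$ or $\mathrm O(M)$ \cite{De,Be}.
Each partition $\lambda$ determines a local system $V_\lambda$, the traceless part of the Schur functor $\Sch_\lambda(M)$, and every irreducible algebraic representation of this group arises in that way.

\begin{maintheorem}\label{thm:A}
There are integers $b_i(n,\lambda)$ such that, for all $d\ge 40n^2(i+1)$ and \emph{every} partition $\lambda$,
\[
\dim H^i(U_d;V_\lambda)=b_i(n,\lambda).
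\]
Moreover $b_i(n,\lambda)=0$ whenever $|\lambda|>3i$.
\end{maintheorem}

The stable cohomology was computed for $\lambda=\emptyset$ by Tommasi \cite{To} and for $\lambda=(1)$ by I.~Banerjee \cite{Ba}.
Howe \cite{Ho1} showed that the Hodge--Euler characteristic of each $V_\lambda$ stabilizes, and predicted that the cohomology groups do too.
Aumonier and Das \cite{AD} proved an h-principle and homological stability for hypersurfaces with a fixed number of marked points.
Recently Aumonier \cite{Au} proved a scanning theorem for spaces of maps out of hypersurfaces, and announced a computation with Das of the stable cohomology of Schur functors.

All of these works fix the coefficients and then let $d$ grow.
The reason is that a partition of $r$ is detected by $r$ marked points, and these need not impose independent conditions once $r$ is larger than about $d$.
For a given $d$, such methods reach only finitely many $\lambda$.
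The content of Theorem~\ref{thm:A} is that its range does not involve $\lambda$.

Uniform ranges of this kind go back to Borel's work on arithmetic groups.
Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} deduced from it uniform ranges for mapping class groups, braid groups and automorphism groups of free groups.
Their braid group theorem, combined with \cite{BDPW}, gives the moments of quadratic $L$-functions over function fields.
Their method starts from a sequence of groups with stabilization maps and highly connected complexes, and no such structure is known for the spaces $U_d$.

\begin{remark}
The finitely many numbers $b_i(n,\lambda)$ with $|\lambda|\le 3i$ are determined by explicit spaces of continuous sections, see Section~\ref{sec:fixed}.
This part of Theorem~\ref{thm:A} is a fairly direct consequence of \cite{AD} and is in line with the announcement in \cite{Au}.
The main new assertion is the vanishing of all the other groups.
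\end{remark}

\begin{remark}
We have not tried to optimize the range.
Unlike \cite{AD}, we treat only the ambient variety $\PP^n$.
We do not know whether Theorem~\ref{thm:A} extends to hypersurfaces in an arbitrary smooth projective variety.
\end{remark}

Stabilization maps do exist in the local setting.
For an isolated singularity $f$, let $U(f)$ be the complement of the discriminant in a versal unfolding, and let $M(f)$ be the local system of middle homology groups of the Milnor fibers.
The intersection form on $M(f)$ may be degenerate, but $V_\lambda$ still makes sense, see Section~\ref{sec:traceless}.
Splitting off a simple root deforms $x^{k+1}+h$ to $x^k+h$ and gives a map $U(x^k+h)\to U(x^{k+1}+h)$.

\begin{maintheorem}\label{thm:B}
Let $h(y_1,\dots,y_{n-1})$ be an isolated singularity, of multiplicity at least $8$ if $n$ is odd.
If $k>150(i+1)$, then for every partition $\lambda$ the restriction map
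\[
H^i\big(U(x^{k+1}+h);V_\lambda\big)\longrightarrow H^i\big(U(x^k+h);V_\lambda\big)
\]
is an isomorphism.
\end{maintheorem}

For $h=y^2$ the space $U(x^k+h)$ classifies the braid group and $M$ is the Burau representation at $-1$.
In that case Theorem~\ref{thm:B} is the braid group theorem of \cite{MPPRW}, with a worse constant.
With constant coefficients, the stable cohomology of local discriminant complements is due to Vassiliev \cite{Va}.
Their fundamental groups were presented by L\"onne \cite{Lo} for Brieskorn--Pham singularities.

We borrow from \cite{MPPRW} the idea of comparing the spaces with their monodromy groups through a relative bar construction.
The two inputs to this comparison are different here.
In place of an arc complex, we restrict a perverse sheaf from the versal base to the very degenerate family $g(x)+h(y)$ and sort the roots of $g$ by their real parts.
In place of arithmetic groups and Borel's theorem, we use algebraic groups and the fundamental theorems of invariant theory.

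We apply Theorem~\ref{thm:B} to the Fermat singularity one variable at a time.
This makes its exponents as large as we like, compared with $|\lambda|$, without changing the cohomology.
Marked points then become available, and a growth estimate gives the bound $|\lambda|\le 3i$.
It remains to pass from the Fermat singularity to $U_d$.
The difficulty there comes from hypersurfaces tangent to the hyperplane at infinity, and we handle them inductively by marking the points of tangency.

\subsection{Moduli and the fundamental group}

The local systems $V_\lambda$ descend to the stack $[U_d/\mathrm{GL}_{n+1}]$.
For $d\ge 3$, Peters and Steenbrink \cite{PS} show that the orbit map induces a surjection $H^*(U_d)\to H^*(\mathrm{GL}_{n+1})$.
By the Leray--Hirsch theorem,
\[
H^*(U_d;V_\lambda)\cong H^*([U_d/\mathrm{GL}_{n+1}];V_\lambda)\otimes H^*(\mathrm{GL}_{n+1}).
\]

\begin{corollary}
Theorem~\ref{thm:A} also holds for $[U_d/\mathrm{GL}_{n+1}]$, with different stable values. \qed
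\end{corollary}

Let $\mathfrak u$ be the Lie algebra of the prounipotent radical of the completion of $\pi=\pi_1(U_d)$ relative to the monodromy representation.
For $i=1,2$, the group $H^i(\mathfrak u)$ embeds in $\bigoplus_\lambda H^i(\pi;V_\lambda)\otimes V_\lambda^\vee$ by \cite[Section~3]{Ha}, and $H^i(\pi;V_\lambda)$ embeds in $H^i(U_d;V_\lambda)$.
Theorem~\ref{thm:A} makes these sums finite, which gives an analog of Hain's finite presentation of the Torelli Lie algebra.

\begin{corollary}
If $d\ge 120n^2$ then $\mathfrak u$ is finitely presented.
Its generators involve only $V_\lambda$ with $|\lambda|\le 3$, and its relations only $V_\lambda$ with $|\lambda|\le 6$. \qed
\end{corollary}

\subsection{Averages over finite fields}

For $f\in U_d(\mathbb F_q)$, let $\Theta_f$ be the unitarized Frobenius class on primitive cohomology, and let $\chi_\lambda$ be the character of $V_\lambda$.
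Deligne's equidistribution theorem bounds the average of $\chi_\lambda(\Theta_f)$ by $O(q^{-1/2})$ when $\lambda\ne\emptyset$.
Howe \cite{Ho1,Ho2} computes its limit as $d\to\infty$ for fixed $\lambda$.

\begin{corollary}
Let $d\ge 40n^2(i+1)$ and $|\lambda|>3i$. In all sufficiently large characteristics,
\[
\frac1{\#U_d(\mathbb F_q)}\sum_{f\in U_d(\mathbb F_q)}\chi_\lambda(\Theta_f)=O\big(q^{-(i+1)/2}\big).
\]
The bound on the characteristic and the implied constant depend on $n$, $d$ and $\lambda$.
\end{corollary}

\begin{proof}
By constructibility, the compactly supported \'etale Betti numbers of $V_\lambda$ agree with the complex ones in large characteristic.
By Theorem~\ref{thm:A} and Poincar\'e duality, the top $i+1$ of them vanish.
Now apply the trace formula and the weight bounds of \cite{De}.
\end{proof}

We do not obtain moments of $L$-functions for fixed $q$, as that would also require strong bounds on the unstable Betti numbers.

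\subsection{Outline}
Section~\ref{sec:setup} collects the facts about representations, monodromy and sheaves that we use.
In Section~\ref{sec:comparison} we reduce the vanishing in Theorem~\ref{thm:A} to a statement about Brieskorn--Pham singularities.
Section~\ref{sec:stable} deduces that statement from Theorem~\ref{thm:B} and completes the proof of Theorem~\ref{thm:A}.
Theorem~\ref{thm:B} is proved in Section~\ref{sec:local}, which depends only on Section~\ref{sec:setup}.

\section{Representations and discriminants}\label{sec:setup}

Throughout we put $m=n-1$, and write $\F^k(X)$ for the space of ordered $k$-tuples of distinct points of $X$.
The number of parts of $\lambda$ is denoted by $\ell(\lambda)$.

\subsection{Traceless tensors}\label{sec:traceless}

A \emph{formed space} is a finite-dimensional complex vector space $M$ with a possibly degenerate bilinear form, alternating if $n$ is even and symmetric if $n$ is odd.
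Let $I_r(M)\subset M^r$ be the subscheme cut out by all the equations $\langle v_a,v_b\rangle=0$.
We define $V_\lambda(M)$ by decomposing under $\mathrm{GL}_r$:
\begin{equation}\label{eq:defV}
\cO(I_r(M))=\bigoplus_{\ell(\lambda)\le r}V_\lambda(M)\otimes\Sch_\lambda(\CC^r).
\end{equation}
Thus $V_\lambda(M)$ is the quotient of $\Sch_\lambda(M^\vee)$ by the tensors obtained by inserting the form.
It does not depend on $r$, and it is contravariant for maps preserving the form.

For non-degenerate $M$ we use the following classical facts \cite{We}.
The non-zero $V_\lambda(M)$ are the irreducible representations of the isometry group.
They are self-dual, and $|\lambda|$ is the least $r$ for which $V_\lambda(M)$ occurs in $M^{\otimes r}$.
Consequently
\begin{equation}\label{eq:size}
V_\nu\subset V_\lambda\otimes M^{\otimes k}\quad\Longrightarrow\quad |\nu|\ge|\lambda|-k.
\end{equation}
If $\dim M\ge 2r$, then $M^{\otimes r}$ is the direct sum, over all partial matchings of $\{1,\dots,r\}$, of the traceless tensors on the unmatched factors.
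In particular, for $|\lambda|=r$, the module $\Sch_\lambda(M)$ is the sum of $V_\lambda$ and of various $V_\nu$ with $|\nu|<r$, with multiplicities independent of $M$.

Embed a formed space $K$ in a non-degenerate one $\hM$.
Let $G(K)$ be the group of isometries $\gamma$ of $\hM$ with $(\gamma-1)\hM\subset K$, or equivalently the pointwise stabilizer of $K^\perp$.
It does not depend on $\hM$ and it preserves every subspace containing $K$.
If $K\perp K'$ then $G(K)$ and $G(K')$ commute.
The Lie algebra of $G(K)$ is $K^{(2)}$, which stands for $\Sym^2K$ if $n$ is even and for $\bigwedge^2K$ if $n$ is odd.
If $K=K_0\oplus\rad K$, then $G(K_0)$ is a Levi factor of $G(K)$.
As a representation of it, the Lie algebra $\fn$ of the unipotent radical is a sum of copies of $K_0$ and of $\CC$.

\subsection{Monodromy of a singularity}

We refer to \cite{AGV} for Picard--Lefschetz theory.
For an isolated singularity $f$ in $n$ variables, $U(f)$ consists of the parameters in a small ball of a versal unfolding whose zero set is smooth inside the Milnor ball.
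Up to homotopy, it and the local system $M(f)$ do not depend on the unfolding.
The monodromy is represented by diffeomorphisms fixing the boundary of the Milnor fiber.
Their variation operators $M(f)^\vee\to M(f)$ define a homomorphism
\[
\rho\colon\pi_1U(f)\longrightarrow G(M(f)),
\]
whose image is generated by the transvections or reflections in the vanishing cycles.
The following is a weak form of well-known theorems of Janssen and Ebeling.

\begin{lemma}\label{lem:dense}
If $h$ is as in Theorem~\ref{thm:B} and $f=x^k+h$ with $k\ge1$, then $\rho$ has Zariski dense image.
\end{lemma}

\begin{proof}
For $k=1$ the group is trivial, so let $k\ge 2$ and put $M=M(f)$.
Let $\fg$ be the Lie algebra of the Zariski closure.
The image meets every component of $G(M)$, so it suffices to show $\fg=M^{(2)}$.

We first find a non-zero subspace $W$, spanned by vanishing cycles, with $W^{(2)}\subset\fg$.
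For even $n$, take the span of one vanishing cycle.
For odd $n$, the singularity deforms to one of type $E_{12}$, with principal part $x^2+y_1^3+y_2^7+y_3^2+\dots+y_{n-1}^2$, and we take the span of its vanishing cycles.
This space is non-degenerate of dimension $12$.
The monodromy group of $E_{12}$ is infinite, hence dense in $\mathrm O(W)$ by \cite[Section~4.4]{De}.

Suppose $W\ne M$.
The vanishing cycles span $M$ and form one orbit up to sign, so $W$ is not invariant.
Hence there is a vanishing cycle $\delta\notin W$ and a $w_0\in W$ with $\langle\delta,w_0\rangle\ne0$.
We show $(W+\CC\delta)^{(2)}\subset\fg$, which finishes the proof by induction.

For even $n$ we have $\delta^2\in\fg$.
The bracket $[\delta^2,w_0^2]$ gives $\delta w_0\in\fg$, and then $[\delta^2,w_0w]$ gives $\delta w\in\fg$ for all $w\in W$.

For odd $n$, let $W'=\{w\in W:\delta\wedge w\in\fg\}$.
Conjugating $w_0\wedge w$ by the reflection in $\delta$ shows that $W'\supset W\cap\delta^\perp$.
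Also $W'$ is stable under $\bigwedge^2W$, so it contains $W\cap w^\perp$ for every $w\in W'$ outside $\rad W$.
Two such vectors that are independent modulo $\rad W$ give distinct hyperplanes, so $W'=W$.
\end{proof}

\subsection{Deep complexes}\label{sec:deep}

Call a $\CC$-constructible complex $\cK$ on a complex manifold $X$ \emph{deep} if $\cK[\dim X]$ lies in ${}^pD^{\ge0}$ for the middle perverse t-structure.
We need the following standard properties \cite[Chapter~X]{KS}.
\begin{enumerate}
\item[(D1)] If $j$ is the inclusion of the complement of a hypersurface and $V$ is a local system, then $Rj_*V$ is deep. The fiber of a map of deep complexes is deep.
\item[(D2)] The restriction of a deep complex to \emph{any} complex submanifold is deep. So is its complex of vanishing cycles (the cone of the specialization map) for a submersion to a disc.
\item[(D3)] If $\cK$ is deep and $\iota$ is the inclusion of a locally closed analytic subset of codimension at least $c$, then $\iota^!\cK$ is concentrated in degrees $\ge c$. In particular this holds for $\cK$ itself if its support has codimension at least $c$.
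\end{enumerate}

\subsection{Inclusion--exclusion}

We use Vassiliev's resolution in its sheaf-theoretic form, compare \cite{DH}.
Let $X$ be a smooth connected variety with a local system $V$, and let $\nu\colon T\to X$ be a finite morphism.
Put $X^\circ=X-\nu(T)$.
Let $T_k$ be the variety of ordered $k$-tuples of distinct points in a common fiber of $\nu$, with $T_0=X$.

\begin{lemma}\label{lem:incexc}
If $T_k$ is smooth of pure dimension $\dim X-k$ for $k\le i+1$, then
\begin{align}
\dim H^i(X^\circ;V)&\le\sum_{k\ge0}\dim H^{i-k}(T_k;V)^{\sgn},\label{eq:ie1}\\
\dim H^i(X;V)&\le\dim H^i(X^\circ;V)+\sum_{k\ge1}\dim H^{i-k-1}(T_k;V).\label{eq:ie2}
\end{align}
\end{lemma}

\begin{proof}
The complex $\CC\to\nu_*\CC\to\bigwedge^2\nu_*\CC\to\cdots$, given by wedging with the constant function $1$, resolves the extension by zero of $\CC_{X^\circ}$.
Its $k$th term is the sign-isotypic part of the direct image with compact supports from $T_k$.
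Truncate it at $k=i+1$, replacing that term by the kernel of the differential, and tensor with $V^\vee$.
Put $D=\dim X$.
The last term is supported in dimension at most $D-i-1$, so it contributes to compactly supported hypercohomology only in degrees below $2D-i$.
Both inequalities now follow from the filtration by $k$, in degrees $2D-i$ and $2D-i+1$, and Poincar\'e duality.
\end{proof}

\section{Comparison with a singularity}\label{sec:comparison}

In this section we deduce the vanishing in Theorem~\ref{thm:A} from the following local statement, which is proved in Section~\ref{sec:line}.

\begin{proposition}\label{prop:localvanishing}
Let $f=x_1^{d_1}+\dots+x_n^{d_n}$ with all $d_l>150(i+1)$.
If $|\lambda|>3i$ then $H^i\big(U(f);V_\lambda(M(f))\big)=0$.
\end{proposition}

\subsection{Small singular schemes}

Write $I_f$ for the ideal sheaf generated locally by $f$ and its partial derivatives.
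Recall that polynomials of degree at most $d$ surject onto the functions on any subscheme of length at most $d+1$, and onto $\bigoplus_q\cO/\fm_q^{e_q}$ whenever $\sum e_q\le d+1$.

\begin{lemma}\label{lem:small}
Let $\Gamma$ be the space of forms of degree $d$ on $X=\PP^n$, or an affine space $f_0+\CC[x]_{\le d}$ of functions on $X=\CC^n$.
Let $\gamma\le d$.
For every $f$ outside a closed subvariety of $\Gamma$ of codimension $>\gamma$, we have $I_f\supset\prod_q\fm_q^{e_q}$ for some points $q$ and exponents with $\sum e_q\le n\gamma$.
\end{lemma}

\begin{proof}
By Noetherian induction it suffices to treat a general point $f$ of a smooth irreducible locally closed $Z\subset\Gamma$ of codimension at most $\gamma$.
We claim that $T_fZ$ consists of sections of the integral closure $\overline{I_f}$.
This is a form of Teissier's idealistic Bertini theorem \cite{Te}, and we recall the argument.

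Let $\mathbf f$ be the universal section on $Z\times X$, and let $\cI$ be generated by $\mathbf f$ and its derivatives along $X$.
Shrink $Z$ so that every exceptional divisor $E$ of the normalized blow-up of $\cI$ dominates $Z$.
Near a general point of $E$, a vector field $\partial$ on $Z$ lifts to a vector field $\tilde\partial$ tangent to $E$.
Then $\ord_E\tilde\partial\mathbf f\ge\ord_E\mathbf f\ge\ord_E\cI$, and $\tilde\partial\mathbf f-\partial\mathbf f$ lies in the pullback of $\cI$.
So $\ord_E\partial\mathbf f\ge\ord_E\cI$ for all $E$, which means that $\partial\mathbf f$ is integral over $\cI$.
Restricting to $\{f\}\times X$ proves the claim.

It follows that $\overline{I_f}$ has colength at most $\gamma$, since an ideal of colength $\gamma+1$ containing it would impose $\gamma+1$ independent conditions on $T_fZ$.
If $l_q$ is its colength at $q$ then $\fm_q^{l_q}\subset\overline{I_f}$ near $q$.
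The Brian\c con--Skoda theorem \cite{BS} gives $(\overline{I_f})^n\subset I_f$, so we may take $e_q=nl_q$.
\end{proof}

\subsection{Families of discriminant complements}

The families we meet need not be fiber bundles, but they behave like fiber bundles in low degrees.
Let $\pi\colon\cA\to P$ be a holomorphic submersion, let $j\colon\cU\hookrightarrow\cA$ be the complement of a hypersurface, and let $V$ be a local system on $\cU$.
Call a point of $\cA$ \emph{tame} if near it the pair $(\cA,\cU)$ is a product over $P$.
Call the fiber $\cA_b$ \emph{$\gamma$-tame} if its non-tame points lie in a closed analytic subset of codimension $>\gamma$.

\begin{lemma}\label{lem:families}
\begin{enumerate}
\item If $\cA_b$ is $\gamma$-tame, then $(Rj_*V)|_{\cA_b}\to Rj_{b*}(V|_{\cU_b})$ is an isomorphism on cohomology sheaves in degrees $<\gamma$.
\item Suppose that all fibers are $\gamma$-tame, that $\pi$ is an algebraic vector bundle, and that $\cU$ is Zariski open and invariant under a fiberwise linear $\CC^\times$-action with positive weights.
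Then for $q<\gamma$ the sheaf $R^q(\pi|_{\cU})_*V$ is a local system with stalks $H^q(\cU_b;V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fiber of the map in (1) is deep by (D1) and (D2), and it vanishes at tame points.
By (D3) it is concentrated in degrees $>\gamma$.

In (2), the contracting action identifies the stalk of $R^q(\pi|_{\cU})_*V$ at $b$ with the stalk of $R^qj_*V$ at $0\in\cA_b$.
Likewise it identifies $H^q(\cU_b;V)$ with the stalk of $R^qj_{b*}V$ there.
So (1) computes the stalks.
Tameness is preserved by base change, so the same holds over any holomorphic disc mapping to $P$.
As our sheaf is constructible, it suffices to check local constancy over such discs.
The vanishing cycles of $Rj_*V$ are deep and vanish at tame points, so they are concentrated in degrees $>\gamma$.
By the contracting action again, their stalk at $0\in\cA_b$ is the cone of the specialization map of $R(\pi|_{\cU})_*V$.
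\end{proof}

Suppose that $\cA$ parametrizes hypersurfaces with isolated singularities and that $\cU$ is the non-singular locus.
Then $f$ is tame as soon as the tangent space to the fiber of $\pi$ surjects onto $\cO/I_f$.
Indeed, $\cU$ is then locally pulled back from the product $\Lambda$ of the semiuniversal bases of the singularities, and $\cA\to\Lambda\times P$ is a submersion.

For $f=\sum x_l^{d_l}$ and $e=\min d_l$, let $U^\aff(f)\subset f+\CC[x]_{<e}$ consist of the polynomials with smooth zero set in $\CC^n$.
Weighted scaling identifies $U^\aff(f)$, up to homotopy, with its intersection with a small ball around $f$, and identifies the zero sets with Milnor fibers.
This gives a map $U^\aff(f)\to U(f)$.

\begin{lemma}\label{lem:aff}
If $e>n(i+1)$, then $H^i(U(f);V)\to H^i(U^\aff(f);V)$ is an isomorphism for every local system $V$.
\end{lemma}

\begin{proof}
Let $\cA$ be a small ball in $f+\CC[x]_{\le D}$ with $D$ large, and let $\pi$ record the terms of degree $\ge e$.
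By Lemma~\ref{lem:small} and the preceding criterion, the central fiber is $(i+1)$-tame.
Take stalks at $f$ in Lemma~\ref{lem:families}(1).
\end{proof}

\subsection{Hypersurfaces transverse to a hyperplane}

For the rest of this section assume $d\ge40n^2(i+1)$.
Let $U_d^\circ\subset U_d$ be the locus of hypersurfaces transverse to the hyperplane $\PP^{n-1}=\{x_0=0\}$.

\begin{lemma}\label{lem:transverse}
If $|\lambda|>3i$ then $H^i(U_d^\circ;V_\lambda)=0$.
\end{lemma}

\begin{proof}
Let $P$ be the connected space of non-singular forms of degree $d$ in $x_1,\dots,x_n$.
Setting $x_0=1$ exhibits $U_d^\circ$ as an open subset of $P\times\CC[x]_{<d}$, invariant under rescaling $x_0$.
By Lemma~\ref{lem:small} all fibers over $P$ are $(i+1)$-tame.
By Lemma~\ref{lem:families}(2) and the Leray spectral sequence, it suffices to show that one fiber has no cohomology in degrees $q\le i$.

Take the fiber $U^\aff(f)$ over $f=\sum x_l^d$.
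On it, the primitive homology of the projective hypersurface is $M(f)/R$, where $R=\rad M(f)$ is a constant local system.
The map $I_r(M(f))\to I_r(M(f)/R)$ is a torsor under $R^r$.
Its relative de Rham complex $\cO(I_r(M(f)))\otimes\bigwedge^\bullet(R^\vee\otimes\CC^r)$ therefore resolves $\cO(I_r(M(f)/R))$.
Taking isotypic parts in \eqref{eq:defV} gives a right resolution of $V_\lambda(M(f)/R)$ whose $a$th term is a sum of copies of $V_\nu(M(f))$ with $|\nu|=|\lambda|-a$.
Since $|\nu|>3(q-a)$, these have no cohomology in degree $q-a$, by Lemma~\ref{lem:aff} and Proposition~\ref{prop:localvanishing}.
\end{proof}

\subsection{Marking the points of tangency}

As in \cite{AD}, let $Z^k\subset U_d\times\F^k(\PP^n)$ be the space of non-singular forms with $k$ distinct marked zeros.
Let $P_k$ be the space of $k$ distinct points $p_l\in\PP^n$ together with hyperplanes $\Pi_l\subset T_{p_l}\PP^n$.
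It is simply connected because $n\ge2$.
Taking tangent spaces defines $\pi\colon Z^k\to P_k$.

\begin{lemma}\label{lem:marked}
Let $k\le i$ and $q<i$, and let $V$ be a local system on $Z^k$.
Then $R^q\pi_*V$ is a local system whose stalks are the cohomology groups of the fibers.
The same holds after restricting to a smooth subvariety of $P_k$.
\end{lemma}

\begin{proof}
The space $Z^k$ is open in the vector bundle $\cA\to P_k$ of forms with $f(p_l)=0$ and $\mathrm df(p_l)|_{\Pi_l}=0$.
Its fibers have codimension $nk\le ni$ in the space of all forms.
We show that $(f_0,b_0)\in\cA$ is tame if $f_0$ satisfies the conclusion of Lemma~\ref{lem:small} with $\gamma=(n+1)i$.
Then all fibers are $i$-tame and Lemma~\ref{lem:families}(2) applies.

Let $\Omega$ be a disjoint union of small balls around the singular points of $f_0$ and the marked points of $b_0$, and trivialize $\cO(d)$ on it.
Work near $(f_0,b_0)$.
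On $\cA\times\Omega$, let $\cI$ be generated by $f$ and its derivatives along $\Omega$, and let $\cP$ be the ideal of the marked points.
Then $\cO/\cP^2\cI$ is a finite $\cO_{\cA}$-module.
Forms of degree $d$ surject onto its fiber, since $n(n+1)i+2k\le d$, so they generate it by Nakayama's lemma.

Given a vector field $v$ on $P_k$, choose a vector field $\xi$ on $\Omega$, depending holomorphically on $b$, which moves the pairs $(p_l,\Pi_l)$ with velocity $v$.
Then choose a form $\dot f$, depending holomorphically on $(f,b)$, with
\[
\dot f+\xi f\in\cP^2\cI.
\]
As $\dot f+\xi f\in\cP^2$, the vector field $(\dot f,v)$ is tangent to $\cA$.
As $\dot f\in\cI$, its flow changes $f$ near the singular points only by units and coordinate changes, and so preserves $Z^k$.
Flowing along the lifts of coordinate vector fields gives the required product structure.
\end{proof}

\begin{proposition}\label{prop:vanishing}
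If $d\ge40n^2(i+1)$ and $|\lambda|>3i$ then $H^i(U_d;V_\lambda)=0$.
\end{proposition}

\begin{proof}
We use induction on $i$.
Let $T$ be the variety of pairs $(f,p)$ with $f\in U_d$ and $p$ a singular point of $f|_{\PP^{n-1}}$.
The map $T\to U_d$ is finite because the Gauss map of a smooth hypersurface is finite, and the complement of its image is $U_d^\circ$.
The variety $T_k$ is the preimage under $\pi$ of the evident copy of $\F^k(\PP^{n-1})$ in $P_k$.
For $k\le i+1$ it is smooth of dimension $\dim U_d-k$.
By \eqref{eq:ie2} and Lemma~\ref{lem:transverse}, it suffices to show that $H^{i-k-1}(T_k;V_\lambda)=0$ for $1\le k<i$.

The fiber of the bundle $Z^k\to U_d$ is $\F^k(Y)$, where $Y$ is the hypersurface.
The Gysin sequences for the diagonal stratification of $Y^k$ show that each composition factor of $H^*(\F^k(Y))$ occurs in some $M^{\otimes a}$ with $a\le k$.
For $q\le i-k-1$ we have $|\lambda|-k>3q$.
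So \eqref{eq:size}, the induction hypothesis and the Leray spectral sequence give $H^q(Z^k;V_\lambda)=0$ for all $q\le i-k-1$.

In these degrees $R^q\pi_*V_\lambda$ is constant by Lemma~\ref{lem:marked}.
The first non-zero one would contribute to $H^q(Z^k;V_\lambda)$, so they all vanish.
Thus the fibers of $\pi$ have no cohomology in degrees $\le i-k-1$.
By Lemma~\ref{lem:marked} over $\F^k(\PP^{n-1})$, neither does $T_k$.
\end{proof}

\section{Stability with fixed coefficients}\label{sec:stable}

\subsection{The vanishing line}\label{sec:line}

We do not need to compute the stable cohomology of $U(f)$.
It is enough to bound the rate at which the Betti numbers of fiber powers grow with the number of factors.

\begin{proof}[Proof of Proposition~\ref{prop:localvanishing}]
Suppose $H^i(U(f);V_\lambda)\ne0$.
By Theorem~\ref{thm:B}, applied to one variable at a time, this persists when the exponents are increased.
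We take them pairwise coprime, so that $M=M(f)$ is non-degenerate.
By Lemma~\ref{lem:aff} we may replace $U(f)$ by $U=U^\aff(f)$.
Let $\cY^r\to U$ be the $r$-fold fiber power of the universal affine hypersurface.
We bound the series
\[
\Psi(z,t)=\sum_{r,q}\dim H^q(\cY^r)\,t^q\frac{z^r}{r!}
\]
from both sides.
We write $\preceq$ to mean that each coefficient satisfies the inequality once the exponents are large enough, depending on that coefficient.

\emph{Lower bound.}
The boundaries of the Milnor fibers form a bundle over the whole contractible space $f+\CC[x]_{<e}$, so $\cY^1\to U$ has a continuous section.
Its derived direct image is therefore $\CC\oplus M[-m]$, and
\[
H^q(\cY^r)=\bigoplus_{S\subset\{1,\dots,r\}}H^{q-m|S|}(U;M^{\otimes S}).
\]
Each partial matching of $S$ with $|\lambda|$ unmatched elements gives a copy of $V_\lambda$ in $M^{\otimes S}$.
Putting $w=t^mz$, we get
\begin{equation}\label{eq:lower}
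t^i\,\frac{w^{|\lambda|}}{|\lambda|!}\,e^{w^2/2}\,e^{z}\preceq\Psi.
\end{equation}

\emph{Upper bound.}
Let $Z^s_\aff\subset\cY^s$ be the locus of distinct points, and put $\tau=t^{2n-1}$.
Apply \eqref{eq:ie1} to the space $X$ of polynomials in $f+\CC[x]_{<e}$ with $s$ distinct marked zeros at which the derivative is non-zero, with $T$ recording a singular point.
Then $X^\circ=Z^s_\aff$, and $T_k$ is an affine bundle over $\F^{s+k}(\CC^n)\times(\CC^n-0)^s$ of dimension $\dim X-k$.

The space $\F^{s+k}(\CC^n)$ fibers over the simply connected $\F^s(\CC^n)$, whose Poincar\'e polynomial is $\prod_{l<s}(1+l\tau)$.
The fiber is $\F^k(N)$, where $N$ is $\CC^n$ with $s$ punctures.
Every point of the fat diagonal of $N^k$ is fixed by a transposition, so the fat diagonal has no sign-isotypic compactly supported cohomology.
By Poincar\'e duality, $H^*(\F^k(N))^{\sgn}\cong(H^*(N)^{\otimes k})^{\sgn}$.
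Weighted by $t^k$ and summed over $k$, this has series $(1+t)(1-t\tau)^{-s}$.
Hence the Poincar\'e series of $Z^s_\aff$ is bounded by
\[
(1+t)\Big(\frac{1+\tau}{1-t\tau}\Big)^{s}\,\prod_{l=0}^{s-1}(1+l\tau).
\]
Now $\cY^r$ has one stratum $Z^s_\aff$, of codimension $m(r-s)$, for each partition of $\{1,\dots,r\}$ into $s$ parts.
Summing the Gysin sequences gives
\begin{equation}\label{eq:upper}
\Psi\preceq(1+t)(1-\tau y)^{-1/\tau},\qquad\text{where}\quad y=\frac{1+\tau}{1-t\tau}\cdot\frac{e^{t^{2m}z}-1}{t^{2m}}.
\end{equation}

The outer series in \eqref{eq:lower} and \eqref{eq:upper} do not depend on the exponents.
So the first is bounded by the second coefficientwise, and hence at positive real values where the second converges.
Take $t=w^{-3}$ and $z=w^{3m+1}$, and let $w\to\infty$.
Then $t^{2m}z^2=w^2$, $t^{4m}z^3=w^{3-3m}\le1$ and $\tau z^2=w^{-1}$.
It follows that $y=z+w^2/2+O(1)$, and that the logarithm of the upper bound is $y+O(1)$.
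Thus $w^{|\lambda|-3i}$ is bounded, and $|\lambda|\le3i$.
\end{proof}

\subsection{Independence of the degree}\label{sec:fixed}

\begin{proposition}\label{prop:fixed}
The dimension of $H^i(U_d;V_\lambda)$ is the same for all $d>2i+2(n+1)|\lambda|+3$.
\end{proposition}

Since $2i+6(n+1)i+3<40n^2(i+1)$, this and Proposition~\ref{prop:vanishing} prove Theorem~\ref{thm:A}.

We mark points in the complement of the hypersurface, which has the advantage of being an open condition.
Let
\[
W^r_d=\{(f,p_1,\dots,p_r)\in U_d\times(\PP^n)^r: f(p_l)\ne0\text{ for all }l\}.
\]
For a bundle $E=E_0\oplus E'$ on $\PP^n$ with summands of ranks $1$ and $n$, let $\Gamma(E-0)$ be the space of nowhere vanishing continuous sections.
Let $W^r(E)\subset\Gamma(E-0)\times(\PP^n)^r$ be the open subset where the $E_0$-component of the section is non-zero at each of the $r$ points.
Put $W^r_\infty=W^r(\cO(1)\oplus\cO(1)^n)$.

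\begin{lemma}\label{lem:W}
For $q<\frac{d-3}2-r$, the groups $H^q(W^r_d)$ and $H^q(W^r_\infty)$ are isomorphic as representations of the symmetric group $\mathfrak S_r$.
\end{lemma}

\begin{proof}
Split the jet bundle topologically as $J=\cO(d)\oplus\Omega^1(d)$.
We use two results of Aumonier and Das.
By \cite[Theorem~5.1]{AD}, if non-zero $1$-jets are prescribed at $s$ distinct points, then the jet map from non-singular forms with these jets to sections of $J-0$ with these values is a homology isomorphism in degrees $<\frac{d-1}2-s$.
By \cite[Section~3.1]{AD}, a map from an open subset of a fiber bundle to a fiber bundle over the same base has vanishing relative homology in a given initial range of degrees if it does so on each fiber.

Stratify $(\PP^n)^r$ by the diagonals.
Over a stratum $\F^s(\PP^n)$, apply these results over the space of $1$-jets with non-zero value at the $s$ points.
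We find that the relative homology of the jet map $W^r_d\to W^r(J)$ over that stratum vanishes in degrees $<\frac{d-1}2-s$.
Both spaces are open in the product of a Banach space with $(\PP^n)^r$, so there are compatible Gysin sequences for the strata.
Hence the jet map is a homology isomorphism in degrees $<\frac{d-3}2-r$.

It remains to compare $W^r(J)$ with $W^r_\infty$.
The Euler number of $\Omega^1(d)$ is $((d-1)^{n+1}+(-1)^n)/d\ne0$.
Consider the fiberwise telescope of the sphere bundles of $\cO(N)^n$ along coordinatewise power maps.
It is a $K(\mathbb Q,2n-1)$-fibration with non-zero class in $H^{2n}(\PP^n;\mathbb Q)=\mathbb Q$, so it is a fiberwise rationalization of the sphere bundle of $\Omega^1(d)$.
By compactness, for sufficiently divisible $N$ there is a map of sphere bundles from that of $\Omega^1(d)$ to that of $\cO(N)^n$ with non-zero degree on the fibers.
Extending it radially, and using power maps on line bundles, we obtain equivariant maps over $(\PP^n)^r$:
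\[
W^r(J)\longrightarrow W^r(\cO(N)\oplus\cO(N)^n)\longleftarrow W^r_\infty.
\]

We check that they are homology isomorphisms over each stratum.
There $W^r(E)$ is the pullback of the evaluation fibration $\Gamma(E-0)\times\F^s(\PP^n)\to(E-0)^s|_{\F^s(\PP^n)}$ to $(E-E')^s|_{\F^s(\PP^n)}$, and the base of this fibration is simply connected.
Our maps are homology isomorphisms on the two bundles over $\F^s(\PP^n)$, since they are so on fibers.
On the spaces $\Gamma(E-0)$, which are connected and nilpotent \cite{Mo}, they are rational equivalences by induction over the cells of $\PP^n$.
The Eilenberg--Moore theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
The fiber of $\pi\colon W^1_d\to U_d$ has cohomology $\CC$ in degree $0$ and $M$ in degree $n$.
The derivative is a nowhere vanishing section of $\Omega^1(d)$ on the universal hypersurface.
So the Euler class of $\Omega^1(d)$ lifts to a class on $W^1_d$ with fiberwise compact support and non-zero fiber integral.
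Integrating against it splits $R\pi_*\CC$ as $\CC\oplus M[-n]$. Therefore
\[
H^q(W^r_d)\cong\bigoplus_{S\subset\{1,\dots,r\}}H^{q}\big(U_d;(M[-n])^{\otimes S}\big)
\]
equivariantly.
By Lemma~\ref{lem:W} and induction on $r$, the representation $H^i(U_d;M^{\otimes r})$ of $\mathfrak S_r$ is independent of $d$ when $i+nr<\frac{d-3}2-r$.
Hence so is $\dim H^i(U_d;\Sch_\lambda M)$ for $|\lambda|=r$.
In this range $\dim M\ge2r$, so the result follows from Section~\ref{sec:traceless} by induction on $|\lambda|$.
\end{proof}

\section{The local stability theorem}\label{sec:local}

We now prove Theorem~\ref{thm:B}.
We first establish its analog for the algebraic groups $G(K)$, and then transfer it to the discriminant complements.

\subsection{Cohomology of the algebraic groups}

For an algebraic group $G$, we write $C^*(BG;V)$ for the complex of regular cochains $G^\bullet\to V$, and $H^*(G;V)$ for its cohomology, see \cite[Part~I]{Ja}.
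Let $K\subset M\subset\hM$ be formed spaces with $\hM$ non-degenerate.
The natural map $\Sch_\lambda((M/K)^\vee)\to V_\lambda(M)$ lands in the $G(K)$-invariants.
The next lemma is the source of the uniformity in $\lambda$.

\begin{lemma}\label{lem:invariants}
Let $D=\dim\hM$ and $c=\dim\hM/K$. For every $\lambda$, the map
\[
\Sch_\lambda((M/K)^\vee)\longrightarrow C^*(BG(K);V_\lambda(M))
\]
is an isomorphism on cohomology in each degree $j\ge 0$ with $6c+5j<D$.
\end{lemma}

\begin{proof}
\emph{Suppose first that $\ell(\lambda)>2c+2j$.}
The source is zero, and we must show that $H^j(G(K);V_\lambda(M))=0$.
With notation as in Section~\ref{sec:traceless}, this group is a subquotient of $\mathrm{Hom}_{G(K_0)}(\bigwedge^j\fn,V_\lambda(M))$.
The module $\bigwedge^j\fn$ is spanned by tensors involving at most $j$ vectors of $K_0$.
Each of these is fixed by $G(K_1)$ for some non-degenerate $K_1\subset K_0$ of codimension at most $2j$.
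As $\dim\rad K\le c$, we have $\dim M/K_1\le2c+2j$.

By the first fundamental theorem, $\cO(M^r)^{G(K_1)}$ is generated by $\cO((M/K_1)^r)$ and the pairings of the $K_1$-components.
On $I_r(M)$ the latter are expressed in terms of the former.
As $G(K_1)$ is reductive, $V_\lambda(M)^{G(K_1)}$ is therefore a quotient of $\Sch_\lambda((M/K_1)^\vee)=0$.
So the space of homomorphisms vanishes.

\emph{Now suppose that $r=\ell(\lambda)\le2c+2j$.}
Put $b=c+r$, so that $D-2b>j$.
Consider the Gram map from $\hM^b$ to the space of symmetric or alternating $b\times b$ matrices, whose dimension we call $\beta_b$.
It is a submersion at linearly independent tuples.
So in any fiber the tuples of rank $b-e$, for $e\ge1$, form a set of dimension at most $e(b-e)+D(b-e)-\beta_{b-e}$.
Since $\beta_b-\beta_{b-e}\le e(b-e)+\binom{e+1}2$, this is less than $Db-\beta_b$ by at least
\[
e(D-2b)+2e^2-\binom{e+1}2\ \ge\ D-2b+1\ \ge\ j+2.
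\]
Thus the Gram map is flat, and the dependent tuples have codimension at least $j+2$ in each fiber.

Choose a basis $w_1,\dots,w_c$ of $K^\perp$ containing a basis of $M^\perp$.
Let $Z\subset\hM^c\times\hM^r$ be the scheme of tuples $(w',v)$ satisfying
\[
\langle w'_s,w'_t\rangle=\langle w_s,w_t\rangle,\qquad\langle v_s,v_t\rangle=0,\qquad\langle w'_s,v_t\rangle=0\ \text{ if }w_s\in M^\perp.
\]
It is the preimage of an affine subspace of Gram matrices, which the remaining entries identify with $(M/K)^r$.
So $Z$ is an affine complete intersection.
Writing $\widehat G=G(\hM)$, the fundamental theorems of invariant theory give $\cO(Z)^{\widehat G}=\cO((M/K)^r)$.

Let $Z^\circ\subset Z$ be the open set where $w'$ is linearly independent.
Its complement has codimension at least $j+2$ in the Cohen--Macaulay scheme $Z$, so $H^j(Z^\circ;\cO)=H^j(Z;\cO)$.
By Witt's theorem $Z^\circ=\widehat G\times^{G(K)}I_r(M)$.
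Shapiro's lemma and the reductivity of $\widehat G$ now give
\[
H^j(G(K);\cO(I_r(M)))=H^j(Z^\circ;\cO)^{\widehat G}=H^j(Z;\cO)^{\widehat G}.
\]
This is $\cO((M/K)^r)$ for $j=0$ and zero otherwise.
Take isotypic parts in \eqref{eq:defV}.
\end{proof}

\subsection{Cutting the roots into blocks}

Put $N=k+1$ and let $\mu$ be the Milnor number of $h$.
By finite determinacy we may assume that $h$ is a polynomial.
Choose a closed Milnor ball $\mathbb B$ for $h$, and a closed square $Q\subset\CC$ centered at $0$ with sides parallel to the axes.
Let $A$ be the manifold of monic polynomials $g(x)$ of degree $N$ with all roots in the interior of $Q$.
We take $Q$ so small that, for $x\in Q$, the set $\mathbb B\cap\{h=-g(x)\}$ is either the central fiber or a Milnor fiber of $h$.

Let $\cE$ be the space of polynomials in $(x,y)$ up to some large degree.
To $(g,\epsilon)\in A\times\cE$ we attach the hypersurface
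\[
Y=\{g(x)+h(y)+\epsilon(x,y)=0\}\subset Q\times\mathbb B.
\]
For $\epsilon=0$, it has a singularity of type $x^p+h$ over each root of multiplicity $p\ge2$, and no others.
The family is versal for all of these simultaneously.

Order the roots $\alpha_1,\dots,\alpha_N$ of $g$ by real part.
For $0<c<N$, say that $g$ has a \emph{cut} at $c$ if $\mathrm{Re}\,\alpha_c<\mathrm{Re}\,\alpha_{c+1}$, and draw the vertical line midway between these two roots.
Every $g$ has cuts at $0$ and $N$, given by the vertical sides of $Q$.
For a non-empty set of integers $S\subset[0,N]$, let $O_S\subset A$ be the open set of polynomials with a cut at each element of $S$.
The roots between two consecutive cuts in $S$ form a \emph{block}.

Take a thin neighborhood of $O_S$ in $A\times\cE$, and let $U_S$ be its open subset on which $Y$ is non-singular between the first and the last cut in $S$.
No condition is imposed outside this strip.
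All sets involved are semialgebraic.
So we may choose regular neighborhoods, in order of increasing $|S|$, such that $U_S\subset U_{S'}$ for $S'\subset S$, and such that
\begin{equation}\label{eq:germ}
H^*(U_S;V)=H^*(O_S;\cK),\qquad\cK=(Rj_*V)|_{O_S},
\end{equation}
for every local system $V$, where $j$ is the inclusion of $U_S$.
We write $U_{a,b}$ for $U_{\{a,b\}}$, and so on.
A polynomial with distinct real roots serves as a common basepoint.

For a diagram of chain or cochain complexes indexed by such sets $S$, we write $\Tot$ for the total complex in which the term $S$ is shifted up by $|S|-1$.
Part (2) below is modeled on the Fox--Neuwirth decomposition, in the form used for perverse sheaves in \cite{KaS}.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item For $a<b$ there is a map $U(x^{b-a}+h)\to U_{a,b}$ inducing an isomorphism on cohomology with all local coefficients.
For $S=\{s_0<\dots<s_p\}$, the diagonal map $U_S\to\prod_lU_{s_{l-1},s_l}$ has the same property.
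\item For a local system $V$ on $U_{a,b}$, the complex $\Tot_{\{a,b\}\subset S\subset[a,b]}C^*(U_S;V)$ has cohomology only in degrees $\ge b-a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stratify $O_S$ by the multiplicities of the roots in each block.
We first show that $\cK$ is locally constant on strata.
Let $g_0\in O_S$, and consider a root of $g_0$ of multiplicity $p$ in one of the blocks.
Near this root, a coordinate change depending on $g$ puts each nearby $g$ in the form $\xi^p+\sum_{l\le p-2}c_l(g)\xi^l$.
This maps the germ of $A$ to the base $\Lambda$ of the miniversal unfolding of $\xi^p+h$, and sends the stratum of $g_0$ to $0$.
By versality, the map extends to a classifying map on the germ of $A\times\cE$.
Doing this for every root in the blocks gives a submersion $A\times\cE\to\prod\Lambda$, and locally $U_S$ is the preimage of the product of the discriminant complements.
Hence $Rj_*V$ is locally pulled back from $\prod\Lambda$, which proves the claim.
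This also shows that the stalk of $\cK$ at $g_0$ is the cohomology of the corresponding product of spaces $U(x^p+h)$.

Shrinking each block linearly towards its barycenter is a deformation retraction of $O_S$ which preserves strata until the last moment.
Its image is the stratum on which each block is a single point.
This stratum is contractible, since shrinking the roots on the far left and on the far right in the same way leaves a convex set.
So $H^*(O_S;\cK)$ is the stalk of $\cK$ at any point of this stratum, compare \cite[Section~3.7]{KS}.
Such a point also lies in the corresponding stratum of each $O_{s_{l-1},s_l}$, and (1) follows.

By \eqref{eq:germ} and the Mayer--Vietoris resolution, the complex in (2) is $R\Gamma_Z(O_{a,b};\cK)[-1]$.
Here $Z$ is the set of polynomials with no cut strictly between $a$ and $b$, that is, those whose block lies on one vertical line.
The complex $\cK$ is deep by (D1) and (D2).
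A stratum on which the block has $s$ distinct roots has complex codimension $b-a-s$, and $Z$ meets it in a submanifold of real codimension $s-1$.
By (D3), it contributes to $R\Gamma_Z(O_{a,b};\cK)$ only in degrees $\ge(b-a-s)+(s-1)=b-a-1$.
\end{proof}

Next we describe the local systems.
Consider a rectangle in $Q$ standing on the bottom edge, with no root on its boundary.
Let $Y'$ be the part of $Y$ above the rectangle and $Y''$ the part above its bottom side.
When $Y'$ is non-singular, we have groups $H_m(Y')$ and $H_m(Y',Y'')$, which depend only on the set of enclosed roots.
For the rectangle between the cuts $a<b$ we denote them by $M_{a,b}$ and $L_{a,b}$.
These are local systems on $U_{a,b}$, and we use the same names for their stalks at the basepoint.

Under Lemma~\ref{lem:blocks}, $M_{a,b}$ corresponds to $M(x^{b-a}+h)$, so it has dimension $(b-a-1)\mu$.
The space $Y''$ is homotopy equivalent to the Milnor fiber of $h$, so there is an exact sequence $0\to M_{a,b}\to L_{a,b}\to\CC^\mu\to0$.
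The part of $Y$ above a cut retracts to its bottom fiber, so the Mayer--Vietoris sequence shows that $L$ is additive.
On $U_{a,b,c}$, for $a<b<c$, we therefore have
\begin{equation}\label{eq:L}
L_{a,c}=L_{a,b}\oplus L_{b,c},\qquad M_{a,c}/M_{a,b}\cong L_{b,c},\qquad M_{a,c}/M_{b,c}\cong L_{a,b}.
\end{equation}

The subspaces $M_{a,b}$ and $M_{b,c}$ of $M_{0,N}$ are orthogonal.
Put $G_{a,b}=G(M_{a,b})$, with the conventions $M_{a,a}=L_{a,a}=0$.
The boundaries $\partial Y'$ form a bundle over the whole contractible neighborhood of $O_{a,b}$.
So variation defines homomorphisms $\rho_{a,b}\colon\pi_1U_{a,b}\to G_{a,b}$, and $\rho_{a,c}=\rho_{a,b}\rho_{b,c}$ on $\pi_1U_{a,b,c}$.
Their images are dense by Lemma~\ref{lem:dense}.

The radical of $M_{a,b}$ is the fixed space of the classical monodromy.
By the Thom--Sebastiani theorem, that operator is the tensor product of the monodromies of $x^{b-a}$ and $h$, and the first factor has distinct eigenvalues.
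Hence $\dim\rad M_{a,b}\le\mu$.

Let $\hM$ be a smallest non-degenerate space containing $M_{a,b}$.
Let $K\subset M_{a,b}$ be the subspace belonging to a block with $p$ fewer roots.
Then $D=(b-a-1)\mu+\dim\rad M_{a,b}$ and $c=p\mu+\dim\rad M_{a,b}$.
So Lemma~\ref{lem:invariants} applies in degree $j$ whenever
\begin{equation}\label{eq:range}
6p+5j+6<b-a.
\end{equation}

\subsection{An acyclic bar complex}

Fix $r$, and for $a<b$ put
\[
R_{a,b}=H_*\big(U_{a,b};\Sym(L_{a,b}\otimes\CC^r)\big).
\]
By Lemma~\ref{lem:blocks}(1) and \eqref{eq:L}, the inclusions $U_{a,b,c}\subset U_{a,c}$ define associative products $R_{a,b}\otimes R_{b,c}\to R_{a,c}$.
Projection to $H_0$ with coefficients in $\Sym^0$ is a multiplicative augmentation $\varepsilon$.
For any $a$, write $\sigma\in R_{a,a+1}$ for the class of a point with coefficient $1$.

\begin{lemma}\label{lem:central}
For $a<b<N$ there are isomorphisms $\phi\colon R_{a+1,b+1}\to R_{a,b}$, compatible with products and augmentations, such that $\sigma u=\phi(u)\sigma$ in $R_{a,b+1}$.
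\end{lemma}

\begin{proof}
We move one simple root over the top of the others.
Consider the polynomials in $A$ having a simple root $\alpha$ whose imaginary part exceeds that of every other root.
Define open sets $O'_S$, spaces $U'_S$, local systems $L'_{a,b}$ and groups $R'_{a,b}$ as before, using only the other $N-1$ roots and rectangles lying below $\alpha$.
The shrinking argument for Lemma~\ref{lem:blocks}(1) applies to $O'_S$.
It still applies if we require $\alpha$ to lie to the left or right of some of the groups into which the cuts divide these roots.
Imposing such conditions therefore does not change the homology.

If $\alpha$ lies to the right of the block, we are in $O_{a,b}$, and we get $R'_{a,b}\cong R_{a,b}$.
If it lies to the left, we are in $O_{a+1,b+1}$, and we get $R'_{a,b}\cong R_{a+1,b+1}$.
Both isomorphisms preserve augmentations.
They are multiplicative, as one sees by placing $\alpha$ on the same side of two consecutive blocks.
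Let $\phi$ be the resulting composite.

Now require only that $\alpha$ lie to the right of the $a$ roots preceding the block, and to the left of the roots following it.
This subset of $O'_{a,b}$ is contained in $O_{a,b+1}$, and inclusion of rectangles maps $L'_{a,b}$ to $L_{a,b+1}$.
We obtain a map $R'_{a,b}\to R_{a,b+1}$.
Computed with $\alpha$ to the left of the block it gives $\sigma u$, and computed with $\alpha$ to the right it gives $\phi(u)\sigma$.
\end{proof}

For a partition $\nu$ and $0\le t\le b$, use the projections in \eqref{eq:L} to form the chain complex
\[
\cB_{t,b}(\nu)=\Tot_{b\in S\subset[t,b]}C_*\big(U_S;\Sch_\nu(L_{\min S,b})\big).
\]

\begin{lemma}\label{lem:acyclic}
If $b-t\ge2i+1$ then $H_i(\cB_{t,b}(\nu))=0$.
\end{lemma}

\begin{proof}
Every Schur functor is a summand of some $\Sym(-\otimes\CC^r)$, so we may use this functor instead.
Call the resulting complexes $\cB_t$.
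By the dual of Lemma~\ref{lem:blocks}(2), the quotient $\cB_{t-1}/\cB_t$ has homology only in degrees $>b-t$.
Hence $H_i(\cB_{b-i})\to H_i(\cB_t)$ is surjective for all $t\le b-i$.

Filter $\cB_t$ by $p=|S|-1$.
The first page is spanned by the symbols $[u_1|\cdots|u_p]$ with $u_l\in R_{s_{l-1},s_l}$ and $t\le s_0<\dots<s_p=b$.
Its differential is
\[
\partial[u_1|\cdots|u_p]=\varepsilon(u_1)[u_2|\cdots|u_p]+\sum_{l=1}^{p-1}(-1)^l[u_1|\cdots|u_lu_{l+1}|\cdots|u_p].
\]
Define a map to the first page of $\cB_{t-1}$ by
\[
\theta[u_1|\cdots|u_p]=\sum_{l=0}^p(-1)^l[\phi u_1|\cdots|\phi u_l|\sigma|u_{l+1}|\cdots|u_p].
\]
In $\partial\theta$, the terms in which $\sigma$ is multiplied by a neighbor cancel in pairs by Lemma~\ref{lem:central}.
The term in which $\varepsilon$ is applied to $\sigma$ gives $[u_1|\cdots|u_p]$, and the remaining terms cancel against $\theta\partial$.
Thus $\partial\theta+\theta\partial$ is the inclusion.

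So $\cB_t\to\cB_{t-1}$ is zero on second pages, and it strictly lowers the filtration on homology.
The filtration on $H_i$ has $i+1$ steps.
Therefore the surjection $H_i(\cB_{b-i})\to H_i(\cB_t)$ is zero when $t\le b-2i-1$.
\end{proof}

\subsection{Comparing with the algebraic groups}

From now on, replace each $U_S$ by the simplicial set of singular simplices with all vertices at the basepoint.
Then each $\rho_{a,b}$ defines a simplicial map from $U_{a,b}$ to the nerve $BG_{a,b}$.
For $b\in S\subset[a,b]$, consider $BG_{a,t}\times U_S$, where $t=\min S$.
If $b\in S'\subset S$ and $t'=\min S'$, there is a map
\[
BG_{a,t}\times U_S\longrightarrow BG_{a,t'}\times U_{S'},\qquad(\gamma,u)\longmapsto(\gamma\,\rho_{t,t'}(u),u).
\]
It is simplicial because $G_{a,t}$ and $G_{t,t'}$ commute.
These maps form a strictly commutative diagram over $BG_{a,b}$.
For a finite-dimensional algebraic representation $V$ of $G_{a,b}$, put
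\[
\cD_{a,b}(V)=\Tot_{b\in S\subset[a,b]}C^*(BG_{a,\min S}\times U_S;V),
\]
where cochains are regular in the group variables.
This is an exact functor of $V$, and $\cD_{a,a}(V)\simeq V$.

\begin{proposition}\label{prop:D}
If $a<b$ and $H^i(\cD_{a,b}(V))\ne0$, then $i\ge2$ and $b-a\le24(i-1)$.
\end{proposition}

\begin{proof}
Pair each $S$ not containing $a$ with $S\cup\{a\}$, and put $t=\min S$.
By Lemma~\ref{lem:blocks}(1), the map between the two terms is induced by $U_{a,t}\times U_S\to BG_{a,t}\times U_S$.
Since $\rho_{a,t}$ has dense image, $H^j(G_{a,t};V)\to H^j(U_{a,t};V)$ is bijective for $j=0$ and injective for $j=1$.
So the fiber of this map has cohomology only in degrees $\ge2$, and the same follows for $\cD_{a,b}(V)$.

As $6i+12\le24(i-1)$ for $i\ge2$, it remains to prove that $H^i(\cD_{a,b}(V))=0$ when $b-a>6i+12$.
Let $\hM$ be a smallest non-degenerate space containing $M_{a,b}$.
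The variety $G(\hM)/G_{a,b}$ is quasi-affine, so every representation of $G_{a,b}$ embeds in a representation of $G(\hM)$ by \cite{BHM}.
Taking a right resolution, we reduce to the case $V=V_\lambda(\hM)$.

The maps of Lemma~\ref{lem:invariants} assemble into a map
\[
\cD'=\Tot_{b\in S\subset[a,b]}C^*\big(U_S;\Sch_\lambda((\hM/M_{a,\min S})^\vee)\big)\longrightarrow\cD_{a,b}(V).
\]
Filter its cone by $p=b-\min S$.
The $p$th graded piece is the total complex of Lemma~\ref{lem:blocks}(2) for the cuts $b-p$ and $b$, or the single term $S=\{b\}$ if $p=0$.
Its coefficients are the cone of
\[
\Sch_\lambda((\hM/M_{a,b-p})^\vee)\longrightarrow C^*(BG_{a,b-p};V).
\]
By \eqref{eq:range}, this map is an isomorphism in degrees $j\le i+1-p$.
So its cone lies in degrees $\ge i+1-p$.
This also holds for $p\ge i+2$, because the cone always lies in degrees $\ge-1$.
By Lemma~\ref{lem:blocks}(2), every graded piece lies in degrees $\ge i+1$.
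Hence $H^i(\cD')\to H^i(\cD_{a,b}(V))$ is surjective.

Finally we show $H^i(\cD')=0$.
The terms with $\min S=a$ together contribute only in degrees $\ge b-a$, so we may discard them.
For $t>a$, by \eqref{eq:L}, the module $\hM/M_{a,t}$ is an extension of the trivial module $\hM/M_{a,b}$ by $L_{t,b}$, naturally in $t$.
The remaining complex therefore has a finite filtration whose graded pieces are duals of complexes $\cB_{a+1,b}(\nu)$.
These have no homology in degree $i$ by Lemma~\ref{lem:acyclic}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

Recall that $N=k+1$, so that $U_{k,N}$ is contractible and $G_{k,N}$ is trivial.
Put $V'=V_\lambda(M_{0,N})$ and $V=V_\lambda(M_{0,k})$.
For $a\le k$, let $E_a$ and $\overline E_a$ be the fibers of the restriction maps
\[
C^*(U_{a,N};V')\to C^*(U_{a,k,N};V)\qquad\text{and}\qquad C^*(BG_{a,N};V')\to C^*(BG_{a,k};V)
\]
respectively, and put $E_N=V'$.
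Each $H^q(E_a)$ is a finite-dimensional algebraic representation of $G_{0,a}$, and it vanishes for $q<0$.
By Lemma~\ref{lem:blocks}(1), the map defining $E_0$ is the one in Theorem~\ref{thm:B}.
So it suffices to prove that
\begin{equation}\label{eq:claim}
H^j(E_a)=0\qquad\text{whenever }j\ge0\text{ and }a+24j\le24(i+1).
\end{equation}

For such $a$ and $j$ we have $6a+5j+6\le144(i+1)+6<k$.
By \eqref{eq:range}, Lemma~\ref{lem:invariants} computes both complexes defining $\overline E_a$ in degrees $\le j$.
By \eqref{eq:L}, the map $M_{0,k}/M_{a,k}\to M_{0,N}/M_{a,N}$ is an isomorphism.
Hence $H^j(\overline E_a)=0$.

To compare $\overline E_a$ with $E_a$, consider the restriction map
\[
\Tot_{\emptyset\ne S\subset[a,N]}C^*(BG_{a,\min S}\times U_{S\cup\{N\}};V')
\longrightarrow
\Tot_{\emptyset\ne S\subset[a,k]}C^*(BG_{a,\min S}\times U_{S\cup\{k,N\}};V).
\]
In the source, the terms $S$ and $S\cup\{N\}$ cancel for $N\notin S$, leaving only $S=\{N\}$.
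So the augmentation from $C^*(BG_{a,N};V')$ is a quasi-isomorphism.
In the same way, the target is quasi-isomorphic to $C^*(BG_{a,k};V)$.
The fiber of the displayed map is therefore $\overline E_a$.

Filter this fiber by $b=\max S$.
The piece $b=a$ is the quotient complex $E_a$.
For $b>a$, use Lemma~\ref{lem:blocks}(1) to split off the blocks to the right of the cut $b$, and take their cohomology first.
This gives a spectral sequence converging to the cohomology of the $b$th piece, with terms
\[
H^p\big(\cD_{a,b}(H^q(E_b))\big)\qquad\text{in total degree }p+q.
\]
Since $H^j(\overline E_a)=0$, the group $H^j(E_a)$ vanishes provided these terms vanish for all $b>a$ and $p+q=j+1$.

We now prove \eqref{eq:claim} by induction on $j$.
By Proposition~\ref{prop:D}, a non-zero term has $p\ge2$ and $b-a\le24(p-1)=24(j-q)$.
Thus $0\le q<j$ and $b+24q\le a+24j\le24(i+1)$.
The induction hypothesis then gives $H^q(E_b)=0$, so there is no such term.
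This proves \eqref{eq:claim} and Theorem~\ref{thm:B}. \qed

\begin{thebibliography}{MPPRW}

\bibitem[AD]{AD} A.~Aumonier and R.~Das, \emph{Homological stability for the space of hypersurfaces with marked points}, arXiv:2312.03355.

\bibitem[AGV]{AGV} V.~I.~Arnold, S.~M.~Gusein-Zade and A.~N.~Varchenko, \emph{Singularities of differentiable maps}, vols.~I and II, Birkh\"auser, 1985 and 1988.

\bibitem[Au]{Au} A.~Aumonier, \emph{The moduli space of maps from hypersurfaces and its Goodwillie tower}, arXiv:2610.28809.

\bibitem[Ba]{Ba} I.~Banerjee, \emph{Stable cohomology of the universal degree $d$ hypersurface in $\PP^n$}, arXiv:2007.05425.

\bibitem[Be]{Be} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[BDPW]{BDPW} J.~Bergstr\"om, A.~Diaconu, D.~Petersen and C.~Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.

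\bibitem[BHM]{BHM} A.~Bia\l ynicki-Birula, G.~Hochschild and G.~D.~Mostow, \emph{Extensions of representations of algebraic linear groups}, Amer. J. Math. 85 (1963).

\bibitem[BS]{BS} J.~Brian\c con and H.~Skoda, \emph{Sur la cl\^oture int\'egrale d'un id\'eal de germes de fonctions holomorphes en un point de $\CC^n$}, C. R. Acad. Sci. Paris S\'er. A 278 (1974).

\bibitem[DH]{DH} R.~Das and S.~Howe, \emph{Cohomological and motivic inclusion--exclusion}, Compos. Math. 160 (2024).

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Ha]{Ha} R.~Hain, \emph{Relative weight filtrations on completions of mapping class groups}, in Adv. Stud. Pure Math. 52, 2008.

\bibitem[Ho1]{Ho1} S.~Howe, \emph{Motivic random variables and representation stability II: Hypersurface sections}, Adv. Math. 350 (2019).

\bibitem[Ho2]{Ho2} S.~Howe, \emph{Random matrix statistics and zeroes of $L$-functions via probability in $\lambda$-rings}, arXiv:2412.19295.

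\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[KaS]{KaS} M.~Kapranov and V.~Schechtman, \emph{Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. 16 (2020).

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Lo]{Lo} M.~L\"onne, \emph{Braid monodromy of hypersurface singularities}, arXiv:math/0602371.

\bibitem[MPPRW]{MPPRW} J.~Miller, P.~Patzt, D.~Petersen and O.~Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem[Mo]{Mo} J.~M.~M\o ller, \emph{Nilpotent spaces of sections}, Trans. Amer. Math. Soc. 303 (1987).

\bibitem[PS]{PS} C.~Peters and J.~Steenbrink, \emph{Degeneration of the Leray spectral sequence for certain geometric quotients}, Mosc. Math. J. 3 (2003).

\bibitem[Te]{Te} B.~Teissier, \emph{The hunting of invariants in the geometry of discriminants}, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

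\bibitem[To]{To} O.~Tommasi, \emph{Stable cohomology of spaces of non-singular hypersurfaces}, Adv. Math. 265 (2014).

\bibitem[Va]{Va} V.~A.~Vassiliev, \emph{Complements of discriminants of smooth maps: topology and applications}, Amer. Math. Soc., 1992.

\bibitem[We]{We} H.~Weyl, \emph{The classical groups}, Princeton University Press, 1939.

\end{thebibliography}

\end{document}
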